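\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\BC{\mathbb C}\def\BR{\mathbb R}\def\BZ{\mathbb Z}\def\BE{\mathbb E}
\def\calC{\mathcal C}\def\calD{\mathcal D}\def\calF{\mathcal F}
\def\calG{\mathcal G}\def\calH{\mathcal H}\def\calJ{\mathcal J}
\def\calM{\mathcal M}\def\calR{\mathcal R}\def\calS{\mathcal S}
\def\calT{\mathcal T}\def\ba{\mathbf a}\def\sG{\mathsf G}
\def\Tr{\operatorname{Tr}}\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}

\begin{document}
\title{The large genus limit of a matrix model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Garoufalidis and Popescu proved that the planar limit of the formal Hermitian matrix model is analytic in the infinitely many coefficients of the potential. We treat all genera together. The genus $g$ limits have a common domain of convergence. At every nonnegative point of this domain they grow like $(2g)!\,A^{-2g}$, up to a subexponential factor, where $A$ is the height of the barrier of the effective potential. When the top of the barrier is a saddle point, as it is for polynomial potentials, we prove the asymptotic formula predicted by Mari\~no, Schiappa and Weiss, including its constant. We deduce an asymptotic equivalent for the number of maps, and of triangulations, whose genus is proportional to their size.
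\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Formal matrix models and their genus expansion}

To a sequence $\ba=(a_n)_{n\ge1}$ we attach the potential
\[
V(x)=\frac{x^2}{2}-U(x),\qquad U(x)=\sum_{n\ge1}\frac{a_n}{n}x^n .
\]
The formal integral of $\exp(-N\Tr V(M))$ over Hermitian matrices of size $N$, divided by its Gaussian value, has logarithm $\sum_{g\ge0}N^{2-2g}\calF_g$. The \emph{genus $g$ limit} is
\[
\calF_g(\ba)=\sum_{\sG}\frac1{|\mathrm{Aut}\,\sG|}\prod_{v\in\sG}a_{\deg v},
\]
summed over the connected ribbon graphs of genus $g$ with at least one edge. We use the edge grading $\ba^t=(t^{n/2}a_n)$ and write, for fixed $\ba$,
\[
\calF_g(t)=\calF_g(\ba^t)=\sum_n f_{g,n}t^n,\qquad \calM_g(t)=2t\,\calF_g'(t).
\]
Thus $f_{g,n}$ counts graphs with $n$ edges, and $\calM_g$ counts rooted graphs.

The main theorem of Garoufalidis and Popescu \cite[Thm.~1.1]{GP} says that $\calF_0$ is analytic on the ball $\sum|a_n|12^{n/2}<1$, and for even potentials on the ball $\sum|a_n|8^{n/2}<1$. (These balls are labelled there by $1/\sqrt{12}$ and $1/\sqrt8$; we use the normalization that the proof gives.) They ask for the same result in every genus \cite[Problem~1.1]{GP}. To understand the whole expansion one also has to know how large $\calF_g$ becomes as $g\to\infty$. This is our main subject.

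\subsection{The domain of convergence and the instanton action}

Given $R=c^2$ and $S$, define $p_k=p_{-k}$ by
\[
U'\bigl(S+c(z+z^{-1})\bigr)=\sum_{k\in\BZ}p_kz^k .
\]
The system
\begin{equation}\label{eq.RS}
R=1+cp_1,\qquad S=p_0
\end{equation}
has a unique solution $(\calR,\calS)$ in formal power series of $\ba$, and its coefficients are nonnegative \cite[Sec.~1.4]{GP}. For $\ba\ge0$, let $t_c(\ba)$ be the supremum of the $t$ for which $\calR(\ba^t)$ and $\calS(\ba^t)$ are finite. Set
\[
\calD=\{\ba\in\BC^{\mathbb N}: t_c(|\ba|)>1\}.
\]
This set contains the two balls above (Remark~\ref{rem.ball}).

A \emph{weight} is a sequence $\ba\ge0$ with $a_n>0$ for some $n\ge3$. It is \emph{subcritical} if it lies in $\calD$, and \emph{even} if $U$ is even. For a subcritical weight, let $R,S$ be the values of $\calR,\calS$, let $\rho$ be the radius of convergence of $U$, and put
\begin{equation}\label{eq.m}
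m(u)=1-c\sum_{k\ge2}p_k\frac{\sinh ku}{\sinh u},\qquad
\Phi(u)=4\int_0^u m(v)\sinh^2v\,dv .
\end{equation}
On $[0,\infty)$ the function $m$ decreases, possibly to the value $-\infty$, and $m(0)>0$ by Lemma~\ref{lem.sub}. Define
\[
u_0=\sup\{u>0:m(u)>0\},\qquad x_0=S+2c\cosh u_0,\qquad A=\Phi(u_0).
\]
In the variable $x=S+2c\cosh u$, the function $\Phi$ is the effective potential felt by one eigenvalue to the right of the support of the equilibrium measure. The \emph{instanton action} $A$ is the height of its barrier.

We always have $x_0\le\rho$. We say that $\ba$ \emph{has a saddle} if $x_0<\rho$. This holds whenever $U'(x)\to\infty$ as $x\uparrow\rho$, and in particular for polynomials.

\subsection{Growth of the genus $g$ limit}

\begin{theorem}\label{thm.1}
{\rm(a)} Every $\calF_g$ converges absolutely on $\calD$. For every weight $\ba$ and every $g\ge0$, the radius of convergence of $\calF_g(t)$ is $t_c(\ba)$.

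{\rm(b)} For every subcritical weight $\ba$,
\[
\lim_{g\to\infty}\left(\frac{\calF_g(\ba)}{(2g)!}\right)^{1/2g}=\frac1A .
\]
\end{theorem}

The coefficients of $\calF_g$ are nonnegative, so $\calF_g(\ba)$ is the maximum of $|\calF_g|$ on the complex polydisc of polyradius $\ba$. Part (b) therefore gives the optimal growth rate on every such polydisc in $\calD$. When there is a saddle we can be more precise.

\begin{theorem}\label{thm.2}
Let $\ba$ be a subcritical weight with a saddle. Let $\nu=2$ if $\ba$ is even and $\nu=1$ otherwise. As $g\to\infty$,
\begin{equation}\label{eq.main}
\calF_g(\ba)\sim K\,\Gamma\bigl(2g-\tfrac52\bigr)A^{\frac52-2g},\qquad
K=\frac{\nu}{(2\pi)^{3/2}\sinh u_0\,\sqrt{|\Phi''(u_0)|}} .
\end{equation}
\end{theorem}

Part (a) of Theorem~\ref{thm.1} settles the problem of \cite{GP}, but it is essentially known; see \cite{BC,ACKM,Ey} for fixed genus and \cite{Mi} for the planar criterion. The new statements are part (b) and Theorem~\ref{thm.2}.

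Growth of order $(2g)!$, governed by the tunnelling of one eigenvalue, was proposed by Shenker and David \cite{Sh,Da}. Formula \eqref{eq.main} is the leading term of the prediction of Mari\~no, Schiappa and Weiss \cite{MSW}, who derived it from an assumed dispersion relation and tested it numerically. The best general result we know is due to Borot, Eynard and Giacchetto \cite{BEG}. It is an upper bound $C^g(2g)!$ for every regular spectral curve, with a constant $C$ that is not optimal. Exact asymptotics are known for the Painlev\'e~I series \cite{Ka} and for intersection numbers \cite{EGGGL}. Directional Borel summability for the Painlev\'e equations is treated in \cite{ALM}.

\subsection{Asymptotics of the coefficients}

Fix a weight $\ba$. Let $\delta$ be the greatest common divisor of the integers of the form $(k_1+\dots+k_r)/2$ with all $a_{k_i}>0$. Then $f_{g,n}=0$ unless $\delta$ divides $n$. Let $\calT$ be the open set of $t\in(0,t_c)$ for which $\ba^t$ has a saddle. Write $A(t)$ and $K(t)$ for the constants of $\ba^t$, and put $\mu(t)=-2tA'(t)/A(t)$.

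\begin{theorem}\label{thm.3}
We have $\mu'>0$ on $\calT$. Let $g\to\infty$ and $n\in\delta\BZ$, with $n/g=\mu(t)$ and $t$ in a compact subset of $\calT$. Then, uniformly,
\begin{equation}\label{eq.llt}
f_{g,n}\sim\frac{\delta K(t)}{\sqrt{2\pi g\,t\mu'(t)}}\;\Gamma\bigl(2g-\tfrac52\bigr)A(t)^{\frac52-2g}\,t^{-n}.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor.maps}
{\rm(1)} Let $g\to\infty$ with $n/g$ in a compact subset of $(2,\infty)$. The number of rooted maps of genus $g$ with $n$ edges is asymptotic to $2n$ times the right side of \eqref{eq.llt}, where $\delta=1$ and, in terms of a parameter $\tau>0$,
\begin{gather*}
t=\frac{2\cosh\tau+1}{4(\cosh\tau+2)^2},\qquad
A=\frac{2\sinh\tau\,(\cosh\tau+2)}{2\cosh\tau+1}-2\tau,\\
\mu=2+\frac{4\tau}{A},\qquad
K=\frac{\sqrt{2\cosh\tau+1}}{8\pi^{3/2}\sinh(\tau/2)\sinh^{3/2}\tau}.
\end{gather*}
{\rm(2)} The same holds for rooted triangulations, with loops and multiple edges allowed, when $3\mid n$ and $n/g$ is in a compact subset of $(6,\infty)$. Here $\delta=3$ and
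\begin{gather*}
t^3=\frac{(\cosh\tau+1)^{1/2}}{2(\cosh\tau+5)^{3/2}},\qquad
A=\frac{\cosh\tau+5}{3}\tanh\frac\tau2-\tau,\\
\mu=6+\frac{6\tau}{A},\qquad
K=\frac{\cosh^{1/2}(\tau/2)}{2(2\pi)^{3/2}\sinh^{5/2}(\tau/2)}.
\end{gather*}
\end{corollary}

By Euler's formula, these intervals are the interiors of the possible ranges of the limit of $n/g$. In this regime Budzinski and Louf counted triangulations \cite{BL1}, and bipartite maps with prescribed degrees \cite{BL2}, up to a factor $e^{o(n)}$. See also \cite{Lo}, where it is noted that exact asymptotics are not available. Equivalents are known for maps with one face; see \cite{EFLW} and its references.

\begin{remark}
For coefficients of mixed sign we obtain only the upper bound given by $|\ba|$. We do not treat the corrections in $1/g$ predicted in \cite{MSW}, or the endpoints of the intervals in Corollary~\ref{cor.maps}.
\end{remark}

\subsection{The plan of the paper}

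Section~\ref{sec.planar} collects the planar data and constructs a conformal map to the Gaussian model. Section~\ref{sec.gauss} estimates the Gaussian WKB series at large order. Section~\ref{sec.fact} expresses $\calM_g$ through a factorization of that series along a contour around the whole support. Section~\ref{sec.contour} uses positivity to move the contour out to the saddle. Theorems~\ref{thm.1} and~\ref{thm.2} are proved in Section~\ref{sec.proofs}, Theorem~\ref{thm.3} in Section~\ref{sec.llt}, and Corollary~\ref{cor.maps} in Section~\ref{sec.ex}.

Several ideas are borrowed. Comparison with the Weber equation is classical for problems with two turning points \cite{Ol}, and the Riemann--Hilbert input comes from \cite{DKMVZ,EM}. The principle that the linear term dominates in a factorially divergent series is Bender's \cite{Be2}. Section~\ref{sec.llt} combines the usual local limit method \cite{Be1} with an insertion of patterns in the spirit of \cite{BGR}.

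\section{The planar data of a subcritical weight}\label{sec.planar}

Let $\alpha=S-2c$, $\beta=S+2c$, $I=[\alpha,\beta]$ and $\Delta(x)=(x-\alpha)(x-\beta)$. We take $\sqrt\Delta\sim x$ at infinity, with cut $I$.

\begin{lemma}\label{lem.sub}
For a subcritical weight, $\beta<\rho$ and $m(0)>0$.
\end{lemma}

\begin{proof}
For $t<t_c$, the quantities $\tilde R=\tilde c^2=t\calR(\ba^t)$ and $\tilde S=\sqrt t\,\calS(\ba^t)$ satisfy
\begin{equation}\label{eq.tilde}
\tilde R=t(1+\tilde cp_1),\qquad \tilde S=tp_0,
\end{equation}
where the $p_k$ are computed from the fixed function $U$ at $(\tilde R,\tilde S)$. The largest coefficient of $(\tilde S+\tilde c(z+z^{-1}))^n$ is that of $z^0$ or $z^1$. So finiteness of $p_0$ and $p_1$ forces $\tilde S+2\tilde c\le\rho$. The left side increases strictly with $t$, and hence $\beta<\rho$.

Let $q_k$ be the coefficient of $z^k$ in $U''(S+c(z+z^{-1}))$. Then $kp_k=c(q_{k-1}-q_{k+1})$. Differentiating \eqref{eq.tilde} at $t=1$ gives
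\[
\tilde R'=R+q_0\tilde R'+cq_1\tilde S',\qquad \tilde S'=S+q_1\tilde R'/c+q_0\tilde S'.
\]
Thus $(1-q_0-q_1)(\tilde R'/c+\tilde S')=c+S$, and so $q_0+q_1<1$. By \eqref{eq.RS} we have $1=R(1-q_0+q_2)$. Therefore $m(0)=1-R(q_1+q_2)=R(1-q_0-q_1)>0$.
\end{proof}

\begin{remark}\label{rem.ball}
For $a_n=12^{-n/2}$, the pair $(R,S)=(4/3,1/\sqrt3)$ solves \eqref{eq.RS}, with $\beta<\rho$. Suppose that $|a_n|\le\theta\,12^{-n/2}$ with $\theta<1$. At the same pair, the right sides of \eqref{eq.RS} for $|\ba|^t$ are at most the left sides when $t$ is slightly larger than $1$. This bounds the iteration that produces $\calR$ and $\calS$, so $\ba\in\calD$. For even sequences use $a_{2n}=8^{-n}$ and the pair $(3/2,0)$.
\end{remark}

Write $x=S+c(z+z^{-1})$ with $z=e^u$ and $|z|>1$. The planar resolvent is
\[
W_0=\frac1{cz}-\sum_{k\ge2}p_kz^{-k}=\frac1x+O(x^{-2}).
\]
Put $y=V'-2W_0$ and $\phi(x)=\int_\beta^xy$. By \eqref{eq.RS},
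\[
y=\frac{m(u)}R\sqrt{\Delta(x)},\qquad \phi(x)=\Phi(u).
\]
Here $m$ is holomorphic as a function of $x$ in the ellipse $S+2c\cosh(\Re u)<\rho$. If there is a saddle, then $x_0$ is a simple zero of $y$, and we set
\begin{equation}\label{eq.kappa}
\kappa=-\phi''(x_0)=\frac{|\Phi''(u_0)|}{\Delta(x_0)}>0,\qquad\text{where}\quad\sqrt{\Delta(x_0)}=2c\sinh u_0 .
\end{equation}

\begin{lemma}\label{lem.dA}
If $\ba$ is subcritical with a saddle, then $A(t)$ is analytic near $t=1$, and
\[
-2A'(1)=(x_0+S)\sqrt{\Delta(x_0)}>0 .
\]
\end{lemma}

\begin{proof}
Analyticity holds because the zero $x_0$ is simple. Rescale $x$ by $\sqrt t$ as in \eqref{eq.tilde}. The form $y\,dx$ of $\ba^t$ becomes $\tilde y\,dx$, where $\tilde y=x/t-U'(x)-2\tilde W_0$ and $\tilde W_0=1/x+O(x^{-2})$. At $t=1$, the function $\partial_t\tilde y$ is holomorphic off $I$ and equals $-x+O(x^{-2})$ at infinity. Its product with $\sqrt\Delta$ is holomorphic near $I$. The function $-\frac12((x+S)\sqrt\Delta)'$ has the same properties, so the two agree by Liouville's theorem. Now integrate from $\beta$ to $x_0$. There are no boundary terms, since $y$ vanishes at both ends.
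\end{proof}

For the Gaussian potential we write $\xi$ for $x$, and
\[
\varphi(\xi)=\int_2^\xi\sqrt{s^2-4}\,ds,\qquad \varphi(2\cosh v)=\Phi_0(v)=\sinh2v-2v .
\]
On the imaginary axis $|m-1|\le1-m(0)<1$. So $\Phi$, like $\Phi_0$, maps $i\BR$ monotonically onto itself. Both functions are odd. Both have critical points of cubic type at $\pi i\BZ$ and no others on $i\BR$. Both send $\pi i$ to $-2\pi i$, and both decrease by $4\pi i$ when $u$ increases by $2\pi i$.

It follows that $v=\Phi_0^{-1}\circ\Phi$ is conformal near $i\BR$, is odd, and commutes with translation by $2\pi i$. Then $\xi=2\cosh v$ defines a real conformal map from a neighborhood of $I$ to a neighborhood of $[-2,2]$, with
\begin{equation}\label{eq.xi}
\varphi(\xi(x))=\phi(x).
\end{equation}
The same construction applies to all small real polynomials $U$, and it depends holomorphically on small complex perturbations of the numbers $cp_k$. If $\ba$ is even, $\xi(x)$ is odd.

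\section{The Gaussian model at large order}\label{sec.gauss}

Give $\BC$ the metric $|d\varphi|=|\xi^2-4|^{1/2}|d\xi|$, and let $d(\xi)$ be the distance to $[-2,2]$. The function $\varphi$ maps the upper half-plane conformally onto the complement of the half-strip $\{\Re\varphi\ge0,\ -2\pi\le\Im\varphi\le0\}$. The segment $[-2,2]$ goes to the short side. So the plane is glued from two copies of this region, and the metric is Euclidean except for cone points of angle $3\pi$ at $\pm2$. This description shows the following.
\begin{itemize}
\item The complement of $[-2,2]$ is foliated by geodesic rays along which $d$ is the arc length. We call them \emph{normals}.
\item The curvature is nonpositive and $[-2,2]$ is a geodesic, so $d$ is convex along geodesics.
\item The inverse of $\varphi$ continues from $(0,\infty)$ to the slit plane $|\arg\varphi|<\pi$, and $d=|\varphi|$ there.
\end{itemize}

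Put $\partial=d/d\varphi$ and $\gamma=(\xi^2-4)^{-3/2}$. The behavior at $\pm2$ and at infinity gives $|\gamma|\le C_0/d$ everywhere, and $\varphi\gamma\to1/6$ as $\xi\to2$. Define $\psi_0=1$, $\chi_0=0$, and
\begin{equation}\label{eq.rec}
\chi_{k+1}=\partial\chi_k+\gamma\psi_k,\qquad \partial\psi_{k+1}=-\gamma\chi_{k+1},\qquad\psi_{k+1}(\infty)=0 .
\end{equation}
By induction, for $k\ge1$ these functions are holomorphic off $[-2,2]$ and vanish at infinity. Moreover $\psi_k$ is even and $\chi_k$ is odd.

\begin{proposition}\label{prop.gauss}
There is a constant $C$ such that the following hold for all $k\ge1$.

{\rm(a)} Off $[-2,2]$ we have $|\chi_k|+|\psi_k|\le C\,k!\,d^{-k}$.

{\rm(b)} On $(2,\infty)$ we have $|\chi_k|+k|\psi_k|\le C\,(k-1)!\,\varphi^{-k}$. Locally uniformly there, as $k\to\infty$,
\[
\chi_k\sim\frac{(-1)^{k-1}(k-1)!}{2\pi\,\varphi^k}.
\]
\end{proposition}

\begin{proof}
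(a) Let $B_j=\sup|\chi_j|d^j/j!$. Integrating along the normal to infinity gives
\[
|\psi_j|\le C_0B_j(j-1)!\,d^{-j},\qquad |\gamma\psi_j|\le C_0^2B_j(j-1)!\,d^{-j-1}\qquad(j\ge1).
\]
Suppose that $F$ is holomorphic off $[-2,2]$ with $|F|\le d^{-j-1}$, and let $l=k-j\ge1$. Apply Cauchy's inequality on the flat disc of radius $ld/(k+1)$, and then Stirling's formula:
\[
|\partial^lF|\le l!\,\frac{(k+1)^{k+1}}{l^l(j+1)^{j+1}}\,d^{-k-1}\le C\sqrt{j+1}\,\frac{(k+1)!}{(j+1)!}\,d^{-k-1}.
\]
The last bound also holds for $l=0$. By \eqref{eq.rec} we have $\chi_{k+1}=\sum_{j=0}^k\partial^{k-j}(\gamma\psi_j)$. Hence
\[
B_{k+1}\le C\Bigl(1+\sum_{j=1}^kj^{-3/2}B_j\Bigr).
\]
Since $\sum j^{-3/2}<\infty$, Gronwall's inequality shows that $(B_k)$ is bounded.

(b) As a function of $\varphi$, $\gamma$ is holomorphic and $O(1/|\varphi|)$ in the slit plane. So $\gamma=\int_0^\infty e^{-\omega\varphi}\hat\gamma(\omega)\,d\omega$ for $\varphi>0$, where
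\[
\hat\gamma(\omega)=\frac1{2\pi i}\int e^s\,\gamma(s/\omega)\,\frac{ds}\omega
\]
is taken along a fixed Hankel contour. The function $\hat\gamma$ is bounded and continuous on $(0,\infty)$, and it tends to $1/6$ at infinity.

Under the Laplace transform, $\partial$ becomes multiplication by $-\omega$, and multiplication by $\gamma$ becomes convolution with $\hat\gamma$. So \eqref{eq.rec} gives
\begin{equation}\label{eq.laplace}
\chi_k=(-1)^{k-1}\int_0^\infty e^{-\omega\varphi}\omega^{k-1}b_k(\omega)\,d\omega,
\end{equation}
where $b_1=\hat\gamma$ and
\[
b_{k+1}(\omega)=b_k(\omega)-\int_0^1\!\!\int_0^1\hat\gamma(\omega-\omega s)\,\hat\gamma(\omega s-\omega sr)\,b_k(\omega sr)\,(sr)^{k-1}\,dr\,ds .
\]
In the supremum norm, $\|b_{k+1}-b_k\|\le\|\hat\gamma\|^2\|b_k\|/k^2$. Hence the $b_k$ are uniformly bounded and converge uniformly to a function $b_\infty$. This gives the bound on $\chi_k$, and the bound on $\psi_k$ follows by integration.

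By dominated convergence, $b_k$ has the limit $\frac16\prod_{j<k}(1-\frac1{36j^2})$ at infinity. By the product formula for the sine, $b_\infty$ tends to $\frac16\cdot\frac{\sin(\pi/6)}{\pi/6}=\frac1{2\pi}$. The probability density $\varphi^k\omega^{k-1}e^{-\omega\varphi}/(k-1)!$ escapes to infinity as $k\to\infty$, uniformly for bounded $\varphi$. Now \eqref{eq.laplace} gives the asymptotic formula.
\end{proof}

\section{Matching the formal matrix model with a factorization}\label{sec.fact}

Let $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Put
\[
\eta(x)=\frac14\log\frac{x-\beta}{x-\alpha},\qquad P=e^{\eta\sigma_1},\qquad
Q_k=\begin{pmatrix}\psi_k&(-1)^k\chi_k\\ \chi_k&(-1)^k\psi_k\end{pmatrix},
\]
and $J_k(x)=P(x)\,Q_k(\xi(x))\,P(x)^{-1}$. The $J_k$ are holomorphic in a neighborhood of $I$ with $I$ removed. Let $\calJ=\sum_{k\ge0}J_kN^{-k}$. There is a unique factorization
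\begin{equation}\label{eq.fact}
\calG=\calH\calJ,\qquad \calG=1+\sum_{k\ge1}G_kN^{-k},\qquad\calH=1+\sum_{k\ge1}H_kN^{-k},
\end{equation}
in which the $H_k$ are holomorphic near $I$, and the $G_k$ are holomorphic off $I$ and vanish at infinity. Indeed, \eqref{eq.fact} reads
\begin{equation}\label{eq.split}
G_k-H_k=J_k+\sum_{0<j<k}H_jJ_{k-j},
\end{equation}
so $G_k$ and $-H_k$ are the outer and inner Cauchy projections of the right side.

Call a smooth, positively oriented Jordan curve $\calC$ around $I$ \emph{allowed} if $\xi$ extends holomorphically to a neighborhood of $\calC$ and its interior, and sends no point outside $I$ to $[-2,2]$. By Cauchy's theorem, the projections can be taken on any allowed curve.

\begin{proposition}\label{prop.match}
Let $\ba$ be a subcritical weight and $g\ge1$. Then the series $\calM_g(\ba)$ converges, and its sum is the coefficient of $N^{1-2g}x^{-3}$, at $x=\infty$, in
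\[
\bigl(P^{-1}\calG^{-1}\calG'P\bigr)_{11}.
\]
\end{proposition}

\begin{proof}
Call this coefficient $M_g(\ba)$. We first prove the identity for some convergent matrix integrals, and then continue it analytically.

\emph{Step 1: the known expansions.} For each even $L$, Ercolani and McLaughlin \cite{EM} give an open set of real $(a_1,\dots,a_L)$, with $0$ in its closure, on which the following hold. The equilibrium measure $\mu_V$ is regular and supported on one interval. The logarithm of the normalized matrix integral has an expansion $\sum N^{2-2g}F_g$, which can be differentiated term by term. Each $F_g$ is analytic near $0$ with Taylor series $\calF_g$.

For small coefficients the support is $I$ and the Stieltjes transform of $\mu_V$ is $W_0$ \cite{GP}. Also $\partial\calF_g/\partial a_2=t\,\partial_t\calF_g$ for $g\ge1$, as one sees by erasing a marked bivalent vertex. So $\calM_g(\ba)$ is the coefficient of $N^{1-2g}$ in $\BE\Tr M^2$.

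Let $Y$ be the standard matrix of the orthogonal polynomials of degrees $N$ and $N-1$ for the weight $e^{-NV}$. It is holomorphic off $\BR$, has determinant $1$, and satisfies
\[
Y_+=Y_-\begin{pmatrix}1&e^{-NV}\\0&1\end{pmatrix}\ \text{on }\BR,\qquad Y=(1+O(1/x))\,x^{N\sigma_3}\ \text{at infinity}.
\]
Let $\Lambda(x)=\int\log(x-s)\,\mu_V(ds)$, define the constant $\ell$ by $\phi=V-2\Lambda+\ell$, and put
\[
T=e^{-N\ell\sigma_3/2}\,Y\,e^{-N(\Lambda-\ell/2)\sigma_3}.
\]
We conjugate $T$ by $\mathrm{diag}(1,i)$, which turns the usual outer parametrix into $P$. The steepest descent analysis of \cite{DKMVZ,EM} gives a complete expansion of $T$ in powers of $1/N$, uniformly on compact subsets of $(\BC\cup\{\infty\})\setminus I$. The leading term is $P$. The other coefficients are holomorphic off $I$ and vanish at infinity. The same holds for the matrices $T_0$ and $P_0$ of the Gaussian potential.

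By the Christoffel--Darboux formula,
\begin{equation}\label{eq.res}
\BE\Tr(x-M)^{-1}=(Y^{-1}Y')_{11}=NW_0+(T^{-1}T')_{11},
\end{equation}
since the first two expressions have the same jump and vanish at infinity. The density of eigenvalues is exponentially small away from $I$. So the expansion of $\BE\Tr M^2$ is obtained by integrating $x^2/2\pi i$ times \eqref{eq.res} around $I$.

\emph{Step 2: the Gaussian series.} Write $T_0=1+T^{(1)}/\xi+\cdots$. The product $T^{(1)}_{12}T^{(1)}_{21}$ is the recurrence coefficient of index $N$ for the weight $e^{-N\xi^2/2}$, so it equals $1$. Each factor tends to $-1$ and has a complete expansion. Conjugate both $T_0$ and $T$ by the same constant diagonal matrix $1+O(1/N)$, chosen so that both factors become $-1$. This preserves \eqref{eq.res} and the form of the expansions.

The matrix $\Psi=T_0e^{-N\varphi\sigma_3/2}$ has a constant jump, so $\Psi'\Psi^{-1}$ is entire. Its behavior at infinity gives
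\[
\Psi'\Psi^{-1}=-\frac N2(\xi-2\sigma_1)\sigma_3=-\frac N2\,\varphi'P_0\sigma_3P_0^{-1}.
\]
Hence $Q=P_0^{-1}T_0$ satisfies
\[
\partial Q+\gamma\sigma_1Q=-\frac N2[\sigma_3,Q],\qquad Q(\infty)=1 .
\]
The first column of this equation is \eqref{eq.rec}, and the second is \eqref{eq.rec} with $N$ replaced by $-N$. So $Q$ has the expansion $\sum Q_kN^{-k}$.

\emph{Step 3: comparison.} The matrices $Te^{-N\phi\sigma_3/2}$ and $\Psi$ have the same constant jump across $\BR$. By \eqref{eq.xi}, the product $T(x)T_0(\xi(x))^{-1}$ is holomorphic near $I$. By Cauchy's formula so are the coefficients of its expansion. The leading one is $P(x)P_0(\xi(x))^{-1}$, of determinant $1$. Therefore the expansions of
\[
TP^{-1}\qquad\text{and}\qquad T\,T_0(\xi)^{-1}P_0(\xi)P^{-1}
\]
are the series $\calG$ and $\calH$ of \eqref{eq.fact}. Since $P^{-1}P'$ has zero diagonal, \eqref{eq.res} gives $M_g=\calM_g$ on the open set of Step 1, near $0$.

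\emph{Step 4: continuation.} Work in the coordinate $(x-S)/c$, on a fixed curve close to $[-2,2]$. The recursion \eqref{eq.split} shows that $M_g$ is holomorphic in $(a_1,\dots,a_L)$ near $0$. By Step 3 its Taylor series is $\calM_g$.

Now let $\ba$ be a subcritical weight. By Lemma~\ref{lem.sub} and the same argument, $s\mapsto M_g((s^na_n)_n)$ is holomorphic in a neighborhood of $[0,1]$. Its coefficient of $s^n$ at $0$ involves only $a_1,\dots,a_n$, so its Taylor series is $\calM_g(s^2)$. This series has nonnegative coefficients. By Pringsheim's theorem it converges to $M_g(\ba)$ at $s=1$.
\end{proof}

\section{The choice of the contour}\label{sec.contour}

Proposition~\ref{prop.gauss} shows that $J_k$ is small where $d(\xi(x))$ is large. Positivity of the weight lets us push the curve out to distance $A$.

\begin{proposition}\label{prop.contour}
Let $\ba$ be a subcritical weight.

{\rm(a)} For every $r<A$ there is an allowed curve on which $d(\xi(x))>r$.

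{\rm(b)} If $\ba$ has a saddle, there is an allowed curve through $x_0$, and through $-x_0$ if $\ba$ is even, such that $d(\xi(x))>A$ at all its other points. Near $x_0$ it is the arc, orthogonal to $\BR$, on which $\phi$ is real. In the even case it is the mirror image of this arc near $-x_0$.
\end{proposition}

\begin{proof}
Let $E$ be the open ellipse $|\Re u|<u_0$ in the $x$-plane. The quotient $\sinh ku/\sinh u$ is a sum of exponentials $e^{ju}$ with positive coefficients. So $|m(u)|\ge m(\Re u)>0$ in $E$. Also $|\sinh u|^2=\sinh^2\Re u+\sin^2\Im u$. Hence
\begin{equation}\label{eq.metric}
|\Phi'(u)|\ge\Phi'(|\Re u|)\qquad\text{in }E .
\end{equation}

The inequality is strict when $x$ is not real. For real $x<\alpha$, it is strict unless $p_k=0$ for all even $k\ge2$. That happens only for even weights. Indeed, if $a_n>0$ with $n\ge3$ odd, then $p_{n-1}>0$. If $a_1>0$ and $a_n>0$ with $n\ge4$ even, then $S>0$ and $p_{n-2}>0$.

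Give $E$ the metric $|y\,dx|$. It comes from the holomorphic quadratic differential $y^2dx^2$, whose only zeros in $E$ are $\alpha$ and $\beta$. For such a metric on a simply connected domain, two points are joined by at most one geodesic, and there are no geodesic loops \cite[\S14]{St}. The interval $I$ is a geodesic.

Let $X$ be the inverse of $\xi$ near $[-2,2]$. It is an isometry by \eqref{eq.xi}. Continue $X$ analytically along each normal. The image is a geodesic that starts on $I$, and the continuation is possible while this geodesic stays in $E$ and avoids $\alpha$ and $\beta$. By uniqueness of geodesics, it never returns to $I$. By \eqref{eq.metric}, it stays in $E$ while its length is less than $A$. By the strict inequality, it is still in $E$ at length $A$, unless the normal is $(2,\infty)$ or, in the even case, $(-\infty,-2)$.

Define $\xi_0>2$ by $\varphi(\xi_0)=A$. Let $Z=\{\pm\xi_0\}$ in the even case and $Z=\{\xi_0\}$ otherwise, and let $\Omega=\{d\le A\}$. We have extended $X$ to a holomorphic local isometry from a neighborhood of $\Omega\setminus Z$ into $E$. The set $\Omega$ is convex, and near $\xi_0$ it is the round disc $|\varphi|\le A$. So $\Omega\setminus Z$ is convex too. If two of its points had the same image, the geodesic between them would map to a geodesic loop. Thus $X$ is injective on $\Omega\setminus Z$. For (a), take a smooth curve close to $X(\{d=r'\})$, where $r<r'<A$.

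Suppose now that there is a saddle. Near $x_0$ we have
\[
\phi(x)=A-\frac\kappa2(x-x_0)^2+\cdots,
\]
so the set $|\phi|\le A$ consists locally of two opposite curved quadrants, symmetric about $\BR$. The map $X$ extends continuously to $\xi_0$ with value $x_0$, and it sends the nearby part of $\Omega$ onto the left quadrant. The same holds symmetrically at $-\xi_0$ in the even case. These values lie on $\partial E$, so $X$ remains injective on $\Omega$.

Thus $X(\Omega)$ is a closed Jordan domain with piecewise $C^1$ boundary. The function $\xi=X^{-1}$ extends holomorphically across this boundary; near $x_0$ it is $\varphi^{-1}\circ\phi$. Just outside $X(\Omega)$ we have $d(\xi)>A$, except in the quadrants opposite to its corners. The arc described in (b) passes between the two quadrants, and $\phi>A$ on it away from $x_0$. Push the boundary of $X(\Omega)$ slightly outwards and join it smoothly to this arc, and to its mirror image in the even case. This gives the curve.
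\end{proof}

\begin{remark}\label{rem.unif}
The conditions in (b) are stable when $\ba$ is replaced by $\ba^t$ with $t$ near $1$. The saddle and its arc vary smoothly with $t$. Away from $I$ we have $\varphi'(\xi)\ne0$, so the implicit function theorem extends the solution of \eqref{eq.xi} to the same region. A smooth family of curves therefore serves all these weights, and the estimates of the next section are locally uniform in $t$.
\end{remark}

\section{The large genus limit}\label{sec.proofs}

\subsection{The linear term of the factorization}

\begin{lemma}\label{lem.linear}
Let $\calC$ be an allowed curve, and suppose that $\sup_\calC|J_k|\le C(k-1)!\,r^{-k}$ for all $k\ge1$. Then, with $k=2g-1$,
\[
\calM_g(\ba)=\frac1{2\pi i}\oint_\calC\frac{2c\,(s+S)}{\sqrt{\Delta(s)}}\,\chi_k(\xi(s))\,ds
+O\Bigl(\sup_\calC|\psi_k\circ\xi|+\frac{(k-1)!}{k\,r^{k}}\Bigr).
\]
\end{lemma}

\begin{proof}
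Put $\epsilon_k=(k-1)!\,r^{-k}$. Then $\sum_{0<j<k}\epsilon_j\epsilon_{k-j}=O(\epsilon_k/k)$. The Cauchy projections are bounded on $L^2(\calC)$, so \eqref{eq.split} gives
\[
\|H_k\|_2\le C\Bigl(\epsilon_k+\sum_{0<j<k}\|H_j\|_2\,\epsilon_{k-j}\Bigr).
\]
If $\|H_j\|_2\le D\epsilon_j$ for all $j<k$, then $\|H_k\|_2\le(C+C'D/k)\epsilon_k$. Choose $D\ge2C$ large enough to cover the indices $k\le2C'$. Induction then gives $\|H_k\|_2\le D\epsilon_k$ for all $k$.

Consequently, for $x$ near a fixed large circle,
\[
G_k(x)=\frac1{2\pi i}\oint_\calC\frac{J_k(s)}{x-s}\,ds+O(\epsilon_k/k)=O(\epsilon_k).
\]
By the same induction, the coefficients of $\calG^{-1}$ are $O(\epsilon_k)$ there. So the coefficient of $N^{-k}$ in $\calG^{-1}\calG'$ is
\[
-\frac1{2\pi i}\oint_\calC\frac{J_k(s)}{(x-s)^2}\,ds+O(\epsilon_k/k).
\]
For odd $k$ we have $Q_k=(\psi_k+\chi_k\sigma_1)\sigma_3$. With $\theta=2\eta(s)-2\eta(x)$, it follows that
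\[
\bigl(P(x)^{-1}J_k(s)P(x)\bigr)_{11}=\psi_k\cosh\theta+\chi_k\sinh\theta,\qquad
\sinh\theta=\frac{2c\,(s-x)}{\sqrt{\Delta(s)}\sqrt{\Delta(x)}} .
\]
The coefficient of $x^{-3}$ in $1/((x-s)\sqrt{\Delta(x)})$ is $s+S$. Now apply Proposition~\ref{prop.match}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.2}}

Take the curve of Proposition~\ref{prop.contour}(b). On the arc through $x_0$, the point $\xi(x)$ is real and $\varphi(\xi(x))=\phi(x)\ge A$. So Proposition~\ref{prop.gauss}(b) applies there, and by parity it applies on the mirror arc. On the rest of the curve $d(\xi)\ge A+\epsilon$ for some $\epsilon>0$, and Proposition~\ref{prop.gauss}(a) applies. Hence Lemma~\ref{lem.linear} holds with $r=A$, and its error term is $O((k-1)!\,k^{-1}A^{-k})$.

Only the arcs contribute to the integral, up to an exponentially smaller term. In the even case the two contributions are equal. The curve crosses $x_0$ upwards, and Laplace's method gives
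\[
\frac1{2\pi i}\int_{\text{arc}}\phi(s)^{-k}\,ds\sim\frac{A^{1/2-k}}{\sqrt{2\pi k\kappa}} .
\]
Since $k=2g-1$ is odd, we obtain
\[
\calM_g(\ba)\sim\nu\,\frac{2c\,(x_0+S)}{\sqrt{\Delta(x_0)}}\cdot\frac{(k-1)!}{2\pi}\cdot\frac{A^{1/2-k}}{\sqrt{2\pi k\kappa}} .
\]
The error term of the lemma is smaller than this by a factor $k^{-1/2}$. Use $(k-1)!/\sqrt k\sim\Gamma(k-\frac12)$, Equation~\eqref{eq.kappa} and Lemma~\ref{lem.dA}. By Remark~\ref{rem.unif}, uniformly for $t$ near $1$,
\begin{equation}\label{eq.Mg}
\calM_g(t)\sim-2tA'(t)\,K(t)\,\Gamma\bigl(2g-\tfrac32\bigr)A(t)^{\frac32-2g}.
\end{equation}

Finally, $\calF_g(1)=\int_0^1\calM_g(t)\,dt/2t$. The integrand increases with $t$, and $A'(1)<0$. So for small $\epsilon>0$, the interval $[0,1-\epsilon]$ contributes exponentially less than $[1-\epsilon,1]$. On the latter, integrating \eqref{eq.Mg} gives
\[
\calF_g(1)\sim K\,\Gamma\bigl(2g-\tfrac32\bigr)\frac{A^{5/2-2g}}{2g-\frac52},
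\]
which is \eqref{eq.main}. The same argument shows that \eqref{eq.main} holds for $\ba^t$ uniformly on compact subsets of $\calT$. \qed

\subsection{Proof of Theorem~\ref{thm.1}}

(b) Let $r<A$, and take the curve of Proposition~\ref{prop.contour}(a). On it $d(\xi)\ge r'$ for some $r'>r$. So Proposition~\ref{prop.gauss}(a) verifies the hypothesis of Lemma~\ref{lem.linear}, and
\[
\calF_g(\ba)\le\calM_g(\ba)=O\bigl((2g)!\,r^{-2g}\bigr).
\]
Hence the upper limit is at most $1/A$.

For the lower limit, let $\ba^{(L)}$ be the truncation of $\ba$ at a large index $L$. It is a subcritical weight with a saddle, and $\calF_g(\ba)\ge\calF_g(\ba^{(L)})$. By Theorem~\ref{thm.2}, the lower limit is at least $1/A(\ba^{(L)})$. Each $cp_k$ increases to its value at $\ba$ as $L\to\infty$. So the functions $m$ of the truncations decrease pointwise to that of $\ba$. Since
\[
A=4\int_0^\infty\max(m(u),0)\sinh^2u\,du,
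\]
dominated convergence gives $A(\ba^{(L)})\to A(\ba)$.

(a) By \cite[Thm.~1.3]{GP},
\[
(t^2\calF_0')'=\calR\calS^2+\tfrac12(\calR^2-1),
\]
where $\calR$ and $\calS$ are evaluated at $\ba^t$. All coefficients are nonnegative, so $\calF_0(t)$ has radius of convergence $t_c$.

Let $g\ge1$. If $a_n=0$ for all $n\ge3$, then $\calF_g(\ba)=0$. Otherwise Proposition~\ref{prop.match} gives absolute convergence on $\calD$. In particular, for a weight, the radius of convergence is at least $t_c$.

For the reverse inequality, fix a graph $\sG_0$ of genus $g$ with positive weight and at least two faces. Such a graph is obtained by adding handles to a large planar one. Fix a directed edge of $\sG_0$ with different faces on its two sides. Given a rooted planar graph, cut its root edge and the chosen edge of $\sG_0$, and rejoin the four half-edges across the two graphs. The result is connected, and the total number of faces drops by two, so it has genus $g$. Rooted at the chosen half-edge of $\sG_0$, it determines the planar graph. Thus $\calM_g(t)$ dominates, coefficientwise, a nonzero monomial times $\calM_0(t)$. \qed

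\section{Counting by genus and edges}\label{sec.llt}

To extract a single coefficient we need a bound on $\calF_g(t)$ off the positive axis. It comes from the following lemma.

\begin{lemma}\label{lem.bead}
For every weight there are finitely many pairs $(l,w)$, with $w>0$ and with $\delta$ as the greatest common divisor of the integers $l$, that have the following property. For each pair and each $g\ge1$, the series $(1-wt^l)^{2g}\calF_g(t)$ has nonnegative coefficients.
\end{lemma}

\begin{proof}
Call a loop that bounds a face of degree one a \emph{petal}. Call an edge \emph{plain} if it is neither a petal nor a bridge. A graph of genus $g$ has at least $2g$ plain edges. Indeed, a spanning tree and a disjoint spanning tree of the dual graph leave out $2g$ edges. The first tree contains all bridges, and the second contains all petals.

A \emph{bead} is a planar ribbon graph with two legs, of the following shape. One vertex, the center, carries the two legs, some petals, and some bridges. Each bridge leads to a vertex that carries only petals besides that bridge. Inserting a bead on an edge preserves the genus and adds $l$ edges, where $l$ is half the sum of the degrees in the bead.

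Using only degrees $k$ with $a_k>0$, we can make beads with
\begin{itemize}
\item $l=k/2$, for even $k$;
\item $l=(k+k')/2$, for odd $k\ge3$ and odd $k'$;
\item $l=k/2+1$, for even $k\ge4$, if $a_1>0$.
\end{itemize}
These numbers generate $\delta\BZ$. To see this, it suffices to produce $(k'+k'')/2$ for odd degrees $k',k''$. If some odd $k\ge3$ is available, this number is $(k+k')/2+(k+k'')/2-k$. Otherwise $k'=k''=1$, and $1=(k/2+1)-k/2$. Choose finitely many beads whose numbers $l$ generate $\delta\BZ$.

Fix one of these beads. In a graph $\sG$ of genus $g\ge1$, consider the copies of it whose two legs lie on plain edges. Such a copy is determined by its center, and different copies have no common vertex. Erase all these copies at once, joining the legs of each. This gives a graph $\sG'$ of genus $g$, together with a word on each edge that is not a bridge. The letters are the one or two ways to place the bead along the edge. The automorphisms of $\sG$ are those of $\sG'$ that preserve the words.

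Conversely, a system of words on $\sG'$ arises in this way exactly when, after the insertions, no vertex of $\sG'$ is the center of such a copy. Insertions do not change which half-edges of $\sG'$ lie on bridges, and they only turn petals into plain edges. So this condition involves only the words on the petals of $\sG'$. The words on its plain edges are arbitrary.

Each plain edge of $\sG'$ therefore contributes a factor $(1-wt^l)^{-1}$, where $w$ is the total weight of the letters. There are at least $2g$ such factors. Summing over $\sG'$ with the weights $1/|\mathrm{Aut}\,\sG'|$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.3}]
For $0<t<t_c$, the series $\calF_g(t)$ is finite and nonzero, so $wt^l<1$ for each pair. Lemma~\ref{lem.bead} gives
\[
\frac{|\calF_g(te^{i\theta})|}{\calF_g(t)}\le\min_{(l,w)}\left|\frac{1-wt^l}{1-wt^le^{il\theta}}\right|^{2g}.
\]
The integers $l$ have greatest common divisor $\delta$. Hence there is $\epsilon>0$, locally uniform in $t$, such that
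\begin{equation}\label{eq.minor}
|\calF_g(te^{i\theta})|\le e^{-\epsilon g\theta^2}\calF_g(t)\qquad(|\theta|\le\pi/\delta).
\end{equation}

Let $t_g\to t\in\calT$, and let $X_g$ be a random variable that takes the value $j$ with probability $f_{g,j}t_g^j/\calF_g(t_g)$. By the uniform version of Theorem~\ref{thm.2}, for every real $s$,
\[
\BE\exp\Bigl(s\,\frac{X_g-g\mu(t_g)}{\sqrt g}\Bigr)
=e^{-s\sqrt g\,\mu(t_g)}\,\frac{\calF_g(t_ge^{s/\sqrt g})}{\calF_g(t_g)}\longrightarrow e^{t\mu'(t)s^2/2}.
\]
So $(X_g-g\mu(t_g))/\sqrt g$ converges in law to a centered Gaussian variable of variance $t\mu'(t)$. By \eqref{eq.minor}, this variance is at least $2\epsilon$, so $\mu'(t)>0$.

Now let $n=g\mu(t_g)\in\delta\BZ$. Fourier inversion gives
\[
\frac{f_{g,n}t_g^n}{\calF_g(t_g)}=\frac{\delta}{2\pi\sqrt g}\int_{|s|\le\pi\sqrt g/\delta}\BE\,e^{is(X_g-n)/\sqrt g}\,ds .
\]
By \eqref{eq.minor}, the integrand is bounded by $e^{-\epsilon s^2}$. So the right side is asymptotic to $\delta/\sqrt{2\pi g\,t\mu'(t)}$. Together with Theorem~\ref{thm.2}, this proves \eqref{eq.llt}. Uniformity follows by compactness.
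\end{proof}

\section{The extreme edge potential and the cubic potential}\label{sec.ex}

We prove Corollary~\ref{cor.maps}. In both cases $\calT=(0,t_c)$, the number of rooted objects is $2nf_{g,n}$, and the parameter is $\tau=2u_0$.

\subsection{All maps}

Take $a_n=1$ for all $n$. Then $\ba^t$ gives the extreme potential $x^2/2+\log(1-\sqrt t\,x)$ of \cite{GP}, and $t_c=1/12$. For $0<\lambda<1/2$, put
\[
t=\frac{\lambda^2(1-\lambda^2)}{(1+2\lambda^2)^2},\qquad R=\frac1{1-\lambda^2},\qquad S=\lambda c .
\]
Then $1-\sqrt t\,x=(\sqrt t\,c/\lambda)(1-\lambda z)(1-\lambda/z)$. It follows that $cp_k=\lambda^{k+1}/(1-\lambda^2)$ for $k\ge0$, and that \eqref{eq.RS} holds. This is the branch that tends to $(1,0)$ as $t\to0$. Summing the series \eqref{eq.m} gives
\begin{align*}
m(u)&=\frac{1-2\lambda\cosh u}{(1-\lambda^2)(1-2\lambda\cosh u+\lambda^2)},\\
\Phi(u)&=\frac{\sinh2u+2\lambda\sinh u}{1-\lambda^2}-u-\log\frac{e^u-\lambda}{1-\lambda e^u}.
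\end{align*}
Hence $2\lambda\cosh u_0=1$, and at $u_0$ the logarithm equals $3u_0$. Also
\[
|\Phi''(u_0)|=\frac{8\sinh^3\tau}{2\cosh\tau+1},\qquad (x_0+S)\sqrt{\Delta(x_0)}=2(A+2\tau).
\]
With Lemma~\ref{lem.dA}, these give the formulas of part (1). We have $A\sim2\tau^5/45$ as $\tau\to0$ and $A\sim e^\tau/2$ as $\tau\to\infty$. So $\mu$ maps $(0,t_c)$ onto $(2,\infty)$.

\subsection{Triangulations}

Take $a_3=1$ and $a_n=0$ otherwise. The graphs are dual to triangulations, and $\delta=3$. Put $w=t^{3/2}c^3$. For $0<w<1/2$, the system \eqref{eq.RS} is solved by
\[
R=\sqrt{1+8w^2},\qquad S=\frac{(R-1)c}{2w},\qquad t^3=\frac{w^2}{(1+8w^2)^{3/2}} .
\]
Here $m(u)=1-2w\cosh u$ and $\Phi(u)=\sinh2u-2u-\frac{8w}3\sinh^3u$. So $2w\cosh u_0=1$, and
\[
|\Phi''(u_0)|=\frac{4\sinh^3u_0}{\cosh u_0},\qquad (x_0+S)\sqrt{\Delta(x_0)}=6(A+\tau).
\]
These give the formulas of part (2). We have $A\sim\tau^5/120$ as $\tau\to0$ and $A\sim e^\tau/6$ as $\tau\to\infty$. So $\mu$ maps $(0,t_c)$ onto $(6,\infty)$. \qed

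\begin{remark}
With $h=w^2$ and $\theta=3g/n$, the equation $n/g=\mu$ of part (2) becomes
\[
\frac{1-2\theta}6=\frac{h}{(1+8h)\sqrt{1-4h}}\,\log\frac{1+\sqrt{1-4h}}{1-\sqrt{1-4h}} .
\]
This is the equation that Budzinski and Louf \cite{BL1} obtained from the local limit of triangulations of high genus.
\end{remark}

\end{document}
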